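\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\begin{document}
\begin{center}
\Large{Totally Geodesic Submanifolds \\ of Compact Calabi-Yau Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that every closed Riemannian manifold is a $C^\infty$-limit of totally geodesic submanifolds of compact simply connected Calabi-Yau manifolds with full holonomy.
In particular, there is no restriction on the diffeomorphism type of such a submanifold.
The limit cannot be replaced by an equality, even for real analytic metrics.
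The submanifolds are components of the fixed point sets of three commuting involutions.
They are first constructed in Fano manifolds with explicit K\"ahler metrics of positive Ricci curvature.
\end{abstract}

\section{Introduction}

By Yau's theorem \cite{Y}, every K\"ahler class on a compact manifold with trivial canonical bundle contains a Ricci-flat metric.
These metrics are not explicit, and little is known about the geometry which they induce on submanifolds.
A basic problem is to decide which Riemannian manifolds occur as their totally geodesic submanifolds.
Here the curvature of the submanifold is a part of the ambient curvature, so that Nash's embedding theorem \cite{N2} gives no information.

There are general existence theorems if the ambient space is allowed to be incomplete.
The Campbell-Magaard theorem embeds an analytic metric locally as a hypersurface, not totally geodesic in general, of a Ricci-flat space; see \cite{LRTR}, where the lack of a global theory is pointed out.
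In \cite{Br} Bryant proved that every closed oriented real analytic Riemannian 3-manifold is the fixed point set of an anti-holomorphic isometric involution of a Calabi-Yau 3-fold.
As he emphasized, the 3-fold is a germ along the submanifold and is in general neither compact nor complete.
Doicu \cite{Do} obtained such germs in higher dimensions, and Feix \cite{F} and Kaledin \cite{Ka} constructed hyperK\"ahler germs along real analytic K\"ahler manifolds.
Complete ambient spaces are known for special metrics, such as the rank one symmetric spaces \cite{St}.
In the compact case, the metrics on real loci have been studied in particular families, most recently by Chiu-Platt-Spicer \cite{CPS} for collapsing K3-fibred 3-folds.
As far as we know, it has not been decided even which smooth manifolds are totally geodesic in compact Calabi-Yau manifolds.

We determine the closure of the set of metrics which occur: it consists of all metrics on all closed manifolds.

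\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected Riemannian manifold of positive dimension.
Then there exist simply connected projective manifolds $X_\nu$ with Ricci-flat K\"ahler metrics $g_\nu$ of holonomy $SU(\dim_\C X_\nu)$, and embeddings $f_\nu \colon M \to X_\nu$, with the following properties.
\\
$(1)$ $f_\nu(M)$ is a connected component of the common fixed point set of three commuting isometric involutions of $X_\nu$. In particular, it is totally geodesic.
\\
$(2)$ $f_\nu^* g_\nu$ converges to $g$ in the $C^\infty$-topology.
\end{theorem}

The theorem is optimal in the sense that $f_\nu^*g_\nu=g$ cannot be required.
In fact, in dimension at least two, a dense set of real analytic metrics admits no totally geodesic isometric immersion into any closed Einstein manifold (Proposition \ref{sharp}).
We do not control $\dim X_\nu$, so we make no claim on real loci of half dimension as in \cite{Br}.

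By Theorem \ref{main}, every closed manifold, for example every exotic sphere, is totally geodesic in a compact Calabi-Yau manifold, and every nonempty open condition on its metric can be met.
For instance, there are such submanifolds of each dimension at least two with sectional curvature arbitrarily close to $-1$.
By the structural stability of Anosov flows, the geodesic flow of any closed negatively curved manifold is orbit equivalent to a subflow of the geodesic flow of a compact Calabi-Yau manifold.

The proof has two parts.
In one part we describe $M$ by real quadratic equations, following Nash's method \cite{N1}, and add many variables to obtain a Fano manifold.
Adding variables to reach the Fano range is also used by Kiem-Kim-Lee-Lee \cite{KKLL} for derived categories.
Our difficulty is that we need positive Ricci curvature for a metric whose restriction to $M$ is prescribed.
We achieve this in a quotient of the type of a quiver moduli space \cite{Ki}, whose stable locus is chosen so that the equations stay regular for any number of added variables.
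In the other part we realize the Fano manifold as a section of a Calabi-Yau fibration and collapse the fibres, using the work of Tosatti \cite{To} and Hein-Tosatti \cite{HT}.
Collapsing is used to control a real locus also in \cite{CPS}.
To prescribe the limit metric we approximate a positive current by divisors which avoid the real locus, in the manner of Duval-Sibony \cite{DS}.

The paper is organized as follows.
Section 2 contains the general passage from Fano manifolds to Calabi-Yau manifolds.
In Section 3, we find the quadratic equations for $M$.
In Section 4, we construct the Fano manifolds and compute their Ricci curvature.
In Section 5, we prove Theorem \ref{main} and its optimality.

\section{From Fano manifolds to Calabi-Yau manifolds}

We write $dd^c=\sqrt{-1}\partial\bar\partial$, and denote the fixed point set of a map $\sigma \colon B\to B$ by $B^\sigma$.
The letter $c$ in a Monge-Amp\`ere equation stands for the positive constant determined by the total volume.

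\begin{definition}
{\rm A quadruple $(B,\omega,\sigma,\tau)$ is} admissible {\rm if $(B,\omega)$ is a compact connected K\"ahler manifold of positive dimension and positive Ricci curvature, $\sigma$ and $\tau$ are commuting isometric involutions, $\sigma$ is anti-holomorphic with $B^\sigma\ne\emptyset$, and $\tau$ is holomorphic.}
\end{definition}

\begin{theorem}\label{thm-CY}
Let $(B,\omega,\sigma,\tau)$ be admissible, $l\in\mathbb{N}$ and $\epsilon>0$.
Then there exist a projective manifold $X\supset B$ and a Ricci-flat K\"ahler metric on $X$ with the following properties.
\\
$(1)$ $X$ is simply connected and has holonomy $SU(\dim_\C X)$.
\\
$(2)$ $X$ has commuting isometric involutions $\sigma,\tau,\iota$ such that $B$ is a connected component of $X^\iota$, and $\sigma,\tau$ extend the given involutions.
\\
$(3)$ The metrics induced on $B^\sigma$ from $X$ and from $\omega$ differ by less than $\epsilon$ in the $C^l$-norm.
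\end{theorem}

Set $b=\dim_\C B$ and $E=K_B^{-1}$.
The volume form $\omega^b$ defines a Hermitian norm $|\cdot|$ on each power of $E$, and the curvature form of $E$ is $\Ric(\omega)>0$.
The involutions lift canonically to $E$, where $\sigma$ acts anti-linearly.
A section is called {\it invariant} if it is fixed by both of them.

\subsection{Calabi-Yau hypersurfaces in projective bundles}

Let $d\ge 4$ be even, and let $S\in H^0(B,E^d)$ be an invariant section which is transversal to the zero section.
Set $\Delta=S^{-1}(0)$.
Let $P$ be the bundle of lines in $K_B\oplus\mathcal{O}^{\oplus(d-1)}$ and $H$ its hyperplane bundle.
The fibre coordinates are sections $y_0$ of $H\otimes K_B$ and $y_1,\dots,y_{d-1}$ of $H$.
Define
\begin{align*}
X=\{\, S y_0^d+y_1^d-y_2^d+y_3^d+\dots+y_{d-1}^d=0\,\}\subset P,
\end{align*}
and denote the projection by $\pi\colon X\to B$.
We identify $B$ with the section $[0:1:1:0:\dots:0]$.
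The involutions $\sigma,\tau$ lift to $X$.
Define $\iota$ by $y_i\mapsto -y_i$ for $i\ne 1,2$.
These three involutions commute.

\begin{lemma}\label{lem-X}
$(1)$ $X$ is smooth and has a holomorphic volume form $\Omega$.
The fibres over $B\setminus\Delta$ are smooth and pairwise biholomorphic, and the push-forward of $\Omega\wedge\overline{\Omega}$ is a constant multiple of $|S|^{-2/d}\omega^b$.
\\
$(2)$ $X$ is connected and simply connected, and every Ricci-flat K\"ahler metric on $X$ has holonomy $SU(\dim_\C X)$.
\\
$(3)$ $B$ is a connected component of $X^\iota$.
\end{lemma}
{\it Proof.}
$(1)$ At a singular point we would have $y_1=\dots=y_{d-1}=0$, and hence $S=0$ and $dS=0$.
So $X$ is smooth.
Since $K_P=H^{-d}$, the bundle $K_X$ is trivial.
Let $z$ be local coordinates on $B\setminus\Delta$, and let $S(z)$ be the coefficient of $S$ in the corresponding frame.
The substitution $y_0'=S(z)^{1/d}y_0$ identifies each fibre with a fixed Fermat hypersurface $F$.
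It transforms the residue form into $\Omega=S(z)^{-1/d}dz_1\wedge\dots\wedge dz_b\wedge\Omega_F$, which gives the last assertion.
\\
$(2)$ By Kodaira vanishing, $H^q(P,\mathcal{O})=H^q(B,\mathcal{O})=0$ for $q>0$.
Serre duality and the sequence $0\to K_P\to\mathcal{O}_P\to\mathcal{O}_X\to0$ show that $X$ is connected and that $H^q(X,\mathcal{O})=0$ for $0<q<\dim_\C X$.
As $F$ is simply connected, the fundamental group of $\pi^{-1}(B\setminus\Delta)$ is generated by loops in the section, and it surjects onto $\pi_1(X)$.
The Fano manifold $B$ is simply connected, so $\pi_1(X)=1$.
The holonomy is then given by the decomposition theorem \cite{Be}.
\\
$(3)$ $X^\iota$ is the disjoint union of $X\cap\{y_1=y_2=0\}$ and the $d$ sections defined by $y_1^d=y_2^d$ and $y_i=0$ for $i\neq1,2$. \hfill $\Box$

\medskip
Choose a K\"ahler class on $X$ which is preserved by $\tau^*$, $\iota^*$ and $-\sigma^*$, and let $\omega_X$ be its Ricci-flat representative.
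Let $\omega_t$ be the Ricci-flat K\"ahler form in the class of $\pi^*\omega+e^{-t}\omega_X$.
By uniqueness, the three involutions are isometries of $\omega_t$.

We recall \cite[Corollary 1.6]{HT}.
For a fibre space $\pi\colon X\to B$ with compact Calabi-Yau total space and pairwise biholomorphic smooth fibres, $\omega_t$ converges to $\pi^*(\omega+dd^c\varphi)$ in $C^\infty_{\rm loc}$ away from the singular fibres as $t\to\infty$.
Here $\varphi$ is the bounded $\omega$-plurisubharmonic solution of $(\omega+dd^c\varphi)^b=c\,\pi_*(\omega_X^{\dim X})$, and it is smooth away from the critical values of $\pi$.
In our case this is the solution $\varphi_S$ of
\begin{align}\label{MA-S}
(\omega+dd^c\varphi_S)^b=c\,|S|^{-2/d}\omega^b .
\end{align}
Therefore, to prove Theorem \ref{thm-CY}, it is enough to find $S$ such that $\Delta\cap B^\sigma=\emptyset$ and the metrics of $\omega+dd^c\varphi_S$ and $\omega$ are $C^l$-close on $B^\sigma$.

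\subsection{Metrics which are Ricci-flat near the real locus}

\begin{lemma}\label{lem-bergman}
It is enough to prove Theorem \ref{thm-CY} under the following assumption.
For some $m$, there is a basis $s_0,\dots,s_p$ of $H^0(B,E^m)$ which embeds $B$, consists of $\sigma$-invariant eigenvectors of $\tau$, and satisfies $\sum_i|s_i|^2=1$.
\end{lemma}
{\it Proof.}
For large $m$, take an $L^2$-orthonormal basis of $\sigma$-invariant eigenvectors of $\tau$.
The function $m^{-b}\sum|s_i|^2$ converges to a positive constant in $C^\infty$ as $m\to\infty$ \cite{Ti,Z}.
Let $\omega_m$ be the K\"ahler form cohomologous to $\omega$ with $\omega_m^b=c(\sum|s_i|^2)^{-1/m}\omega^b$.
By the inverse function theorem, $\omega_m\to\omega$ in $C^\infty$, and by uniqueness $\sigma,\tau$ are isometries of $\omega_m$.
For the norm defined by $\omega_m^b$, the function $\sum|s_i|^2$ is constant.
In particular $\Ric(\omega_m)>0$.
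So we may replace $\omega$ by $\omega_m$ and rescale the basis. \hfill $\Box$

\medskip
We make this assumption from now on.
Set $Q=\sum_i s_i^2$ and $\rho=-\log|Q|$.
The section $Q$ is invariant, and $\rho\ge0$ vanishes exactly on $B^\sigma$.
In an affine chart $[1:y]$ of the projective space, centered at a real point by an orthogonal transformation, we have
$$\rho=\log(1+|y|^2)-\log|1+\textstyle\sum y_i^2|=2|\mathrm{Im}\,y|^2+O(|y|^4).$$
So $B^\sigma$ is a nondegenerate critical submanifold of $\rho$.
For small $\eta>0$, set
\begin{align*}
\psi_\eta=\frac1m\max\{\eta-\rho,\,0\},\qquad U_\eta=\{\rho<\eta\}.
\end{align*}
On $U_\eta$, the volume form $e^{-\psi_\eta}\omega^b$ is a constant multiple of $|Q|^{-1/m}\omega^b$.
Thus it is locally the squared modulus of a holomorphic volume form.

\begin{lemma}\label{lem-conormal}
For small $\eta$, there exists $\varphi_\eta\in C^{2,1/2}(B)$, smooth on $U_\eta$, such that $\omega+dd^c\varphi_\eta>0$ and
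$$(\omega+dd^c\varphi_\eta)^b=c\,e^{-\psi_\eta}\omega^b.$$
As $\eta\to0$, the metric induced by $\omega+dd^c\varphi_\eta$ on $B^\sigma$ converges in $C^l$ to the one induced by $\omega$.
\end{lemma}
{\it Proof.}
By the Morse-Bott lemma, a neighborhood of $B^\sigma$ is a disc bundle on which $\rho$ is the squared length.
Take finitely many vector fields spanning $TB^\sigma$, lift them horizontally by a metric connection, and multiply them by a cut-off function equal to $1$ near $B^\sigma$.
We get smooth vector fields $V_a$ on $B$ whose flows preserve $\rho$.
So $V_a\psi_\eta=0$.

We use the usual spaces of conormal type.
For a word $I$ in the indices, let $V_I$ be the corresponding product of vector fields.
For $i=0,2$, let $\mathcal{C}^i$ be the Banach space of functions $u$ such that the distribution $V_Iu$ belongs to $C^{i,1/2}(B)$ whenever $0\le|I|\le l$.
The space $\mathcal{C}^0$ is a Banach algebra.
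If $D$ is a second order operator with smooth coefficients, then
\begin{align}\label{commutator}
V_ID=DV_I+\sum_{|I'|<|I|}D_{I'}V_{I'}
\end{align}
with operators $D_{I'}$ of order at most two.
Hence $D\colon\mathcal{C}^2\to\mathcal{C}^0$ is bounded.
By (\ref{commutator}), Schauder theory and induction on $|I|$, the Laplacian is an isomorphism between the subspaces of functions of mean zero.
So the polynomial map
$$u\mapsto(\omega+dd^cu)^b/\omega^b-1$$
between these subspaces is a local diffeomorphism at $0$.

The functions $\psi_\eta$ are uniformly Lipschitz, tend to $0$ uniformly, and are annihilated by each $V_a$.
Therefore $c\,e^{-\psi_\eta}\to1$ in $\mathcal{C}^0$, and we obtain solutions with $\varphi_\eta\to0$ in $\mathcal{C}^2$.
They are smooth on $U_\eta$ by Schauder theory.
With $J$ the complex structure, the functions $dd^c\varphi_\eta(V_a,JV_{a'})$ tend to $0$ in $\mathcal{C}^0$.
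Since the $V_a$ span $TB^\sigma$, their restrictions tend to $0$ in $C^l(B^\sigma)$. \hfill $\Box$

\subsection{Choice of the divisor}

\begin{lemma}\label{lem-divisor}
Fix a small $\eta>0$.
There exist invariant sections $S_\nu$ of $E^{d_\nu}$, where $d_\nu=4m\nu$, which are transversal to the zero section, such that $\chi_\nu=\frac{2}{d_\nu}\log|S_\nu|$ converges to $\psi_\eta$ in $L^1(B)$ and in $C^\infty_{\rm loc}(U_\eta)$.
In particular, $S_\nu$ has no zero on $B^\sigma$ for large $\nu$.
\end{lemma}
{\it Proof.}
For $v$ in the unit sphere of $\C^{p+1}$, set $s_v=\sum v_is_i$.
The map $v\mapsto\log|s_v|\in L^1(B)$ is continuous.
Since $\sum|s_i|^2=1$, its average over the sphere is a constant function, which we denote by $-\kappa$.
Take an equidistributed sequence $v_1,v_2,\dots$ in the sphere and set
$$T_\nu=e^{4\nu\kappa}\prod_{a=1}^\nu s_{v_a}\cdot\sigma(s_{v_a})\cdot\tau(s_{v_a})\cdot\sigma\tau(s_{v_a}),\qquad S_\nu=T_\nu+(e^\eta Q)^{2\nu}.$$
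These sections are invariant.
The functions $\frac2{d_\nu}\log|T_\nu|$ are $\Ric(\omega)$-plurisubharmonic and converge to $0$ in $L^1$.
By Hartogs' lemma, their suprema have upper limit at most $0$.
On the other hand,
$$\frac{2}{d_\nu}\log|(e^\eta Q)^{2\nu}|=\frac{\eta-\rho}{m}.$$
So the holomorphic functions $T_\nu/(e^\eta Q)^{2\nu}$ tend to $0$ locally uniformly on $U_\eta$, which gives the convergence in $C^\infty_{\rm loc}(U_\eta)$.
On $\{\rho>\eta\}$ the same comparison shows that $\chi_\nu\to0$ in measure.
Thus $\chi_\nu\to\psi_\eta$ in measure on $B$.
The functions $\chi_\nu$ are $\Ric(\omega)$-plurisubharmonic and uniformly bounded above, so the convergence holds in $L^1$.

The $\tau$-invariant sections of $E^{d_\nu}$ include all $s_i^{4\nu}$.
So they form a base point free linear system defined over $\R$.
By Bertini's theorem, transversal sections are dense among its real members.
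We replace $S_\nu$ by such a member, so close to it that both convergences are preserved. \hfill $\Box$

\medskip
\noindent
{\it Proof of Theorem \ref{thm-CY}.}
We use three known results.
\\
(a) (Demailly-Koll\'ar \cite[Theorem 0.2]{DK}) If plurisubharmonic functions $u_\nu$ converge in $L^1_{\rm loc}$ to a locally bounded one $u$, then $e^{-au_\nu}\to e^{-au}$ in $L^1_{\rm loc}$ for every $a>0$.
\\
(b) (Ko{\l}odziej \cite{Ko}) On a compact K\"ahler manifold, if the densities in the Monge-Amp\`ere equation are bounded in $L^2$ and converge in $L^1$, then the normalized bounded solutions converge uniformly.
\\
(c) (Savin \cite{Sa}, in the form used by Li \cite[Section 2.5]{Li}) Let $u,u_\nu$ be smooth strictly plurisubharmonic functions on a ball, with $\det(u_{i\bar j})=1$.
If $u_\nu\to u$ uniformly and $\det((u_\nu)_{i\bar j})\to1$ in $C^\infty$, then $u_\nu\to u$ in $C^\infty_{\rm loc}$.

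Fix $\eta$ so that the error in Lemma \ref{lem-conormal} is less than $\epsilon/3$, and take $S_\nu$ as in Lemma \ref{lem-divisor}.
By (a), applied locally with $a=1,2$, the densities $|S_\nu|^{-2/d_\nu}=e^{-\chi_\nu}$ are bounded in $L^2$ and converge to $e^{-\psi_\eta}$ in $L^1$.
By (b), the normalized solutions $\varphi_{S_\nu}$ of (\ref{MA-S}) converge to $\varphi_\eta$ uniformly.
Near each point of $U_\eta$ there are holomorphic coordinates in which $c\,e^{-\psi_\eta}\omega^b$ is the standard volume form.
So (c) implies $\varphi_{S_\nu}\to\varphi_\eta$ in $C^\infty_{\rm loc}(U_\eta)$.

Now take $S=S_\nu$ with $\nu$ large, and then take $t$ large.
Since $B^\sigma$ is a compact subset of $X\setminus\pi^{-1}(\Delta)$, the metric $\omega_t$ satisfies $(3)$.
The properties $(1)$ and $(2)$ follow from Lemma \ref{lem-X}. \hfill $\Box$

\section{Quadratic equations for a Riemannian manifold}

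Let $(M,g)$ be as in Theorem \ref{main}.
Set $n=\dim M$, $k=n+1$, $m_1=2k$ and $m_2=2k+1$.
A regular zero set in a Euclidean space is stably parallelizable.
To remove this restriction, we work in a product with two manifolds of matrices.

For $i=1,2$, let $R_i$ be the manifold of real $2k\times m_i$ matrices of rank $k$.
Consider the projective space with homogeneous coordinates $z=(x,P_1,P_2)$, where $x=(x_0,\dots,x_N)$ and $P_i$ is a $2k\times m_i$ matrix.
We regard
$$W_N=\R^N\times R_1\times R_2$$
as a submanifold of the real affine chart $\{x_0=1\}$.
Let $g_{FS}$ be the Fubini-Study metric, normalized to be Euclidean at the origin of this chart.

\begin{proposition}\label{prop-quadrics}
For $l\in\mathbb{N}$ and $\epsilon>0$, there exist $N$, an embedding $f\colon M\to W_N$ and real quadratic forms $q_1(z),\dots,q_r(z)$, where $r=\dim W_N-n$, with the following properties.
\\
$(1)$ The $q_j$ vanish on $f(M)$, and their differentials on $W_N$ are linearly independent along $f(M)$.
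\\
$(2)$ A positive constant multiple of $f^*g_{FS}$ differs from $g$ by less than $\epsilon$ in the $C^l$-norm.
\\
$(3)$ Let $x\in\C^{N+1}$, and let $a_i$, $p_i$ be complex matrices of sizes $2k\times k$, $k\times m_i$.
Set $z=(x,a_1p_1,a_2p_2)$.
For each $\mathcal{J}\subset\{1,\dots,r\}$, the functions $q_j(z)$, $j\in\mathcal{J}$, of $(x,a_1,p_1,a_2,p_2)$ have linearly independent differentials at every common zero with $z\ne0$.
\end{proposition}
{\it Proof.}
Firstly, we find an embedding with trivial normal bundle.
Let $F$ be a real vector bundle of rank $k$ on $M$ with reduced class $\xi\in\widetilde{KO}(M)$.
It is a quotient of the trivial bundle of rank $m_i$ and a subbundle of the trivial bundle of rank $2k$.
The composition defines a map $P_i\colon M\to R_i$.
The normal space of $R_i$ at $P$ is $\mathrm{Hom}(\ker P,\mathrm{coker}\,P)$.
So the class of $P_i^*TR_i$ is $2km_i-(m_i-k-\xi)(k-\xi)$, whose reduced part is $m_i\xi-\xi^2$.
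Since $k>n$, every reduced class is represented by a bundle of rank $k$.
Using $-\xi$ for $P_1$ and $\xi$ for $P_2$, we get the total reduced class
$$(m_2-m_1)\xi-2\xi^2=\xi-2\xi^2.$$
The inverse power series of $\xi\mapsto\xi-2\xi^2$ has integer coefficients, and $[TM]-n$ is nilpotent.
So we can choose $\xi$ with $\xi-2\xi^2=[TM]-n$.

Let $f_0\colon M\to\R^{N_0}$ be an isometric embedding \cite{N2}, and set
$$f_\lambda=(\lambda f_0,\lambda^2P_1,\lambda^2P_2)\colon M\to W_{N_0}.$$
Then $\lambda^{-2}f_\lambda^*g_{FS}\to g$ in $C^\infty$ as $\lambda\to0$.
Fix $\lambda>0$ so that $(2)$ holds.
The normal bundle of $f_\lambda$ is stably trivial and has rank greater than $n$, so it is trivial.

Secondly, we find polynomial equations.
In a tubular neighborhood, $f_\lambda(M)$ is the regular zero set of a smooth map to a Euclidean space.
After shrinking the neighborhood, we extend this map to the affine chart and approximate it by a polynomial map $\phi$ in $C^{l+2}$ on a large ball.
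By the implicit function theorem, the zero set of $\phi$ in the neighborhood is regular, and it is the image of an embedding which is $C^{l+1}$-close to $f_\lambda$.
So $(2)$ is preserved.

Thirdly, we lower the degree.
Denote all the affine coordinates by $y=(y_a)$, and let $\mu>0$.
For each monomial $y^I$ with $2\le|I|\le\deg\phi$, choose a factorization $y^I=y_ay^{I'}$ and add a coordinate $x_I$ with the equation
$$x_I=\mu\,y^I\quad\text{if $|I|=2$},\qquad x_I=y_a\,x_{I'}\quad\text{if $|I|>2$}.$$
These equations define the graph $x_I=\mu y^I$ regularly.
On this graph $\phi$ coincides with an affine function of $y$ and the $x_I$.
Homogenizing all the equations to degree two, we get quadratic forms satisfying $(1)$.
If $\mu$ is small, $(2)$ still holds.

Finally, $(1)$ and $(2)$ survive a small real perturbation of the $q_j$, with a small change of $f$.
For fixed $\mathcal{J}$, the equations $q_j(z)=0$, $j\in\mathcal{J}$, are regular on $\{z\ne0\}$ if the coefficients of the $q_j$ are included among the variables.
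By generic smoothness, $(3)$ holds on a nonempty Zariski open set of coefficients.
Its real points are dense in the space of real coefficients, so we can achieve $(3)$. \hfill $\Box$

\section{Fano manifolds with prescribed fixed point sets}

This section is devoted to the following theorem.

\begin{theorem}\label{thm-Fano}
Let $(M,g)$ be as in Theorem \ref{main}, $l\in\mathbb{N}$ and $\epsilon>0$.
Then there exist an admissible quadruple $(B,\omega,\sigma,\tau)$ and a diffeomorphism from $M$ onto a connected component of $B^\sigma\cap B^\tau$ such that the induced metric differs from $g$ by less than $\epsilon$ in the $C^l$-norm.
\end{theorem}

We fix $N$, $f$ and $q_1,\dots,q_r$ as in Proposition \ref{prop-quadrics}, and set $k_0=1$, $k_1=k_2=k$.

\subsection{The ambient quotients}

For integers $K,L\ge0$, consider the vector space with coordinates
\begin{align*}
&x,\ a_1,\ p_1,\ a_2,\ p_2\quad\text{as in Proposition \ref{prop-quadrics} $(3)$},\\
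&e_j\in\C,\quad u_j\in\C^K\quad(0\le j\le r),\qquad \zeta_i\in\mathrm{Mat}(L\times k_i,\C)\quad(0\le i\le2).
\end{align*}
Let $G=(\C^\times)^{r+1}\times\prod_{i=0}^2GL(k_i,\C)$.
An element $(t_0,\dots,t_r,h_0,h_1,h_2)$ acts by
\begin{align*}
&x\mapsto h_0x,\qquad p_i\mapsto h_ip_i,\qquad a_i\mapsto h_0a_ih_i^{-1}\quad(i=1,2),\\
&e_0\mapsto t_0e_0,\qquad e_j\mapsto t_je_jh_0^{-1}\quad(j\ge1),\qquad u_j\mapsto t_ju_j,\qquad\zeta_i\mapsto t_0\zeta_ih_i^{-1}.
\end{align*}
We regard $z=(x,a_1p_1,a_2p_2)$ as a row vector and denote it also by $p_0$.
Then $p_0\mapsto h_0p_0$.
Define vectors
\begin{align*}
w_0=(e_0,\,u_0,\,\zeta_0p_0,\,\zeta_1p_1,\,\zeta_2p_2),\qquad w_j=(e_jz,\,u_j)\quad(j\ge1),
\end{align*}
and matrices $A_{ij}$ with $k_i$ columns by
\begin{align*}
A_{00}=\zeta_0,\quad A_{0j}=e_j,\quad
A_{i0}=\begin{pmatrix}\zeta_i\\ \zeta_0\otimes a_i\end{pmatrix},\quad A_{ij}=e_ja_i\qquad(i=1,2,\ j\ge1).
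\end{align*}
They transform as $w_j\mapsto t_jw_j$ and $A_{ij}\mapsto t_jA_{ij}h_i^{-1}$.
We will often use the following fact:
\begin{align}\label{entries}
\text{every entry of $A_{ij}p_i$ is an entry of $w_j$.}
\end{align}
Let $A_i$ be the matrix obtained by stacking $A_{i0},\dots,A_{ir}$.
Let $\mathcal{V}_{K,L}$ be the open set on which $w_j\ne0$ for all $j$ and $\mathrm{rank}\,A_i=k_i$ for all $i$.
On this set, put
\begin{align*}
N_j=|w_j|^2>0,\qquad D_i=\sum_{j=0}^r\frac{A_{ij}^*A_{ij}}{N_j}>0 .
\end{align*}

\begin{lemma}\label{lem-quotient}
$(1)$ $G$ acts freely and properly on $\mathcal{V}_{K,L}$, and $Z_{K,L}=\mathcal{V}_{K,L}/G$ is a compact complex manifold.
\\
$(2)$ The forms $\gamma_j=dd^c\log N_j\ge0$ and $\beta_i=dd^c\log\det D_i$ descend to $Z_{K,L}$.
The sum $\gamma=\sum_j\gamma_j$ is the pull-back of a K\"ahler form by the holomorphic map $\Pi=([w_0],\dots,[w_r])$ to a product $\mathbf{P}$ of projective spaces.
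\\
$(3)$ There is $C_0>0$ such that $\beta_i+C_0\gamma\ge0$ for each $i$ and $\gamma+\sum_i(\beta_i+C_0\gamma)$ is a K\"ahler form.
\end{lemma}
{\it Proof.}
$(1)$ If an element of $G$ fixes a point, then $t_j=1$ because $w_j\neq0$, and then $h_i=1$ because $A_i$ is injective.
The map $(N_j,D_i)$ is an equivariant map to the quotient of $G$ by its maximal compact subgroup.
So the action is proper, and every orbit meets the set $\{N_j=1,\ A_i^*A_i=1\}$, which is closed in the vector space.
On this set $e_j,u_j,\zeta_i$ are bounded.
So are $a_1,a_2$, since $A_i^*A_i=\zeta_i^*\zeta_i+|A_0|^2a_i^*a_i$.
By (\ref{entries}), $p_0,p_1,p_2$ are bounded as well, and hence so is $x$.
Thus the quotient is compact.
\\
$(2)$ The action changes $\log N_j$ and $\log\det D_i$ by $\log|t_j|^2$ and $-\log|\det h_i|^2$, which are pluriharmonic.
So the forms descend, and $\gamma_j$ is the pull-back of a Fubini-Study form.
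\\
$(3)$ Let $H_j$ be the $j$-th hyperplane bundle on $\mathbf{P}$.
The entries of $A_{ij}$ take values in $H_j$, so the columns of $A_i$ span a $k_i$-plane in a direct sum of copies of the $H_j$.
Their Gram matrix is $D_i$.
This gives a holomorphic map from $Z_{K,L}$ to a Grassmann bundle $\mathrm{Gr}_i\to\mathbf{P}$, and $\beta_i$ is the pull-back of the curvature form of the dual of the tautological determinant bundle.
This form is positive on the fibres of $\mathrm{Gr}_i$.
So, for large $C_0$, $\beta_i+C_0\gamma$ is the pull-back of a K\"ahler form.

It remains to see that the map to $\mathrm{Gr}_0\times\mathrm{Gr}_1\times\mathrm{Gr}_2$ is an immersion.
Locally we fix the $G$-action by setting one entry of each $w_j$ equal to $1$ and one $k_i\times k_i$ submatrix of each $A_i$ equal to the identity.
Then $w_j$ and $A_i$ are holomorphic functions of the image point.
Their entries include $e_j,u_j,\zeta_i$.
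They also include $a_i$, since one entry of $A_0$ is $1$, and $p_0,p_1,p_2$ by (\ref{entries}).
So the map has a local holomorphic left inverse. \hfill $\Box$

\medskip
Write $u\cdot u=\sum_a u_a^2$ for $u\in\C^K$.
Define a closed subset of $Z_{K,L}$ by
\begin{align*}
B_{K,L}=\{F_1=\dots=F_r=0\}/G,\qquad F_j=e_j^2\,q_j(z)+u_j\cdot u_j .
\end{align*}
This is well defined, because $F_j\mapsto t_j^2F_j$.

\begin{lemma}\label{lem-smooth}
The differentials $dF_1,\dots,dF_r$ are linearly independent along the common zero set in $\mathcal{V}_{K,L}$.
In particular, $B_{K,L}$ is a compact complex manifold.
\end{lemma}
{\it Proof.}
Suppose $\sum\lambda_jdF_j=0$ at a common zero, and set $\mathcal{J}=\{j\ge1~|~u_j=0\}$.
Since $u_j$ appears only in $F_j$, we have $\lambda_j=0$ for $j\notin\mathcal{J}$.
For $j\in\mathcal{J}$, the condition $w_j\ne0$ gives $e_j\ne0$ and $z\ne0$.
Hence $q_j(z)=0$ and $dF_j=e_j^2\,d(q_j(z))$.
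By Proposition \ref{prop-quadrics} $(3)$, the remaining $\lambda_j$ vanish. \hfill $\Box$

\subsection{The Ricci curvature}

For small $\delta>0$, set $\delta_0=\delta$ and $\delta_1=\delta_2=\delta^{5/4}$.
Define
\begin{align}\label{omega}
\Phi=\sum_{j=0}^r\log N_j+\sum_{i=0}^2\delta_i\log\det D_i,\qquad
\omega_\delta=dd^c\Phi=\gamma+\sum_{i=0}^2\delta_i\beta_i .
\end{align}
The real orthogonal group $O(K)\times O(L)$ acts on all $u_j$ and $\zeta_i$ by left multiplication.
It commutes with $G$ and preserves $\Phi$ and the $F_j$.

Set $K_0=4(r+1)$, $L_0=4(2k+1)$, $Z'=Z_{K_0,L_0}$ and $B'=B_{K_0,L_0}$.
Let $K\ge K_0$ and $L\ge L_0$.
We regard $B'$ as the submanifold of $B_{K,L}$ on which the last $K-K_0$ entries of each $u_j$ and the last $L-L_0$ rows of each $\zeta_i$ vanish.
We call these the {\it extra} entries and rows.
Let $\omega_*$ be the K\"ahler form on $Z'$ given by Lemma \ref{lem-quotient} $(3)$.
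In this subsection, $C$ and the constants implicit in $O(\cdot)$ depend only on $Z'$ and $\omega_*$.
In particular, they are independent of $\delta$, $K$ and $L$.

\begin{lemma}\label{lem-slice}
Every tangent vector of $B_{K,L}$ is carried to a tangent vector of $B'$ by an element of $O(K)\times O(L)$.
Moreover, if $\delta$ is small, then $\omega_\delta$ is a K\"ahler form on $B_{K,L}$ for all $K\ge K_0$ and $L\ge L_0$.
\end{lemma}
{\it Proof.}
Lift the tangent vector to $\mathcal{V}_{K,L}$.
The real and imaginary parts of the $u_j$ and of their velocities span a subspace of $\R^K$ of dimension at most $K_0$.
Those of the columns of the $\zeta_i$ and of their velocities span a subspace of $\R^L$ of dimension at most $L_0$.
This proves the first assertion.
For small $\delta$ the form $\omega_\delta$ is positive on $Z'$ by Lemma \ref{lem-quotient} $(3)$, so the second one follows. \hfill $\Box$

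\begin{lemma}\label{lem-ricci}
For small $\delta$, there are real $(1,1)$-forms $\alpha,\alpha'$ on $B'$, independent of $K$ and $L$, with the following properties.
\\
$(1)$ $\Ric(B_{K,L},\omega_\delta)|_{B'}=\Ric(B',\omega_\delta)+(K-K_0)\alpha+(L-L_0)\alpha'$.
\\
$(2)$ $\alpha\ge\gamma-C\delta^2\omega_*$.
\\
$(3)$ $\alpha'\ge(1-C\delta^{1/4})\omega_*-C\delta^{-5/4}\gamma$.
\end{lemma}
{\it Proof.}
$(1)$ A local holomorphic section of $\mathcal{V}_{K_0,L_0}\to Z'$, together with the extra variables, gives a chart of $Z_{K,L}$ near a point of $Z'$.
In this chart $\Phi$ is a K\"ahler potential.
The functions $\Phi$ and $F_j$ are unchanged if we change the sign of one extra entry or of one extra row.
So $TB_{K,L}|_{B'}$ is the orthogonal holomorphic direct sum of $TB'$ and of one summand for each extra entry and each extra row.
The metric on a summand is the complex Hessian of $\Phi$ in the corresponding variable, evaluated on $B'$.

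To compute it, regard $\Phi$ as a function of the $N_j$ and the matrices $A_{ij}^*A_{ij}$.
Then
\begin{align*}
\frac{\partial\Phi}{\partial N_j}=\frac{1-\theta_j}{N_j},\qquad\text{where }\ \theta_j=\sum_{i=0}^2\delta_i\,\frac{\tr(D_i^{-1}A_{ij}^*A_{ij})}{N_j}.
\end{align*}
An extra entry of $u_j$ only adds its squared modulus to $N_j$.
So the metric on its summand is $(1-\theta_j)/N_j$.
An extra row $y$ of $\zeta_i$ adds $|yp_i|^2$ to $N_0$ and $y^*y$ to $A_{i0}^*A_{i0}$.
If $i=0$, it also adds $|y|^2a_{i'}^*a_{i'}$ to $A_{i'0}^*A_{i'0}$ for $i'=1,2$.
So the metric on its summand is $y\,G_i\,y^*$, where
\begin{align*}
&G_i=\frac1{N_0}\Big\{(1-\theta_0)\,p_ip_i^*+\delta_i\kappa_iD_i^{-1}\Big\},\\
&\kappa_0=1+\delta^{1/4}\sum_{i'=1}^2D_0\,\tr(D_{i'}^{-1}a_{i'}^*a_{i'}),\qquad\kappa_1=\kappa_2=1.
\end{align*}
The Ricci form is the curvature form of the determinant of the tangent bundle.
Thus $(1)$ holds with
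\begin{align*}
\alpha=-\sum_{j=0}^rdd^c\log\frac{1-\theta_j}{N_j},\qquad\alpha'=-\sum_{i=0}^2dd^c\log\det G_i .
\end{align*}
$(2)$ The coefficient of each $\delta_i$ in $\theta_j$ is a fixed smooth function on $Z'$.
So $\theta_j=O(\delta)$ in $C^2$.
By the definition of $D_i$, the sum $\sum_j\theta_j=\sum_i\delta_ik_i$ is constant.
Therefore $\sum_j\log(1-\theta_j)$ is a constant plus $O(\delta^2)$ in $C^2$, which proves $(2)$.
\\
$(3)$ Set
\begin{align*}
\varepsilon_i=\frac{\delta_i\kappa_i}{1-\theta_0},\qquad
Q_i=p_i^*D_ip_i=\sum_{j=0}^r\frac{(A_{ij}p_i)^*(A_{ij}p_i)}{N_j}\ge0 .
\end{align*}
The functions $\kappa_i$ and $\varepsilon_i/\delta_i$ are defined on $Z'$ and equal $1+O(\delta^{1/4})$ in $C^2$.
Let $n_i$ be the size of $Q_i$.
By the identity $\det(1+XY)=\det(1+YX)$, we have
\begin{align*}
\det G_i=N_0^{-k_i}(\det D_i)^{-1}(\delta_i\kappa_i)^{k_i}\,\varepsilon_i^{-n_i}\det(\varepsilon_i+Q_i).
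\end{align*}
Since $\gamma_0\ge0$, it follows that
\begin{align}\label{alpha1}
\alpha'\ge\sum_i\beta_i-C\delta^{1/4}\omega_*-\sum_idd^c\log\det(\varepsilon_i+Q_i).
\end{align}

If $T$ is a function with values in positive Hermitian matrices, and $v$ is a holomorphic coordinate direction, then
\begin{align*}
(\log\det T)_{v\bar v}=\tr(T^{-1}T_{v\bar v})-\tr(T^{-1}T_v\,T^{-1}(T_v)^*)\le\tr(T^{-1}T_{v\bar v}).
\end{align*}
We apply this to $T=\varepsilon_i+Q_i$, for which $\|T^{-1}\|\le2/\delta_i$.
We have $|(\varepsilon_i)_{v\bar v}|\le C\delta_i\delta^{1/4}|v|^2_{\omega_*}$.
By (\ref{entries}), $Q_i$ is the pull-back of a smooth matrix-valued function on $\mathbf{P}$ by the holomorphic map $\Pi$.
So $\|(Q_i)_{v\bar v}\|\le C|v|_\gamma^2$.
Hence
\begin{align*}
dd^c\log\det(\varepsilon_i+Q_i)\le C\delta^{1/4}\omega_*+C\delta^{-5/4}\gamma .
\end{align*}
Together with (\ref{alpha1}) and $\sum_i\beta_i=\omega_*-(1+3C_0)\gamma$, this proves $(3)$. \hfill $\Box$

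\begin{proposition}\label{prop-positive}
For every sufficiently small $\delta$, there exist $K,L$ such that $(B_{K,L},\omega_\delta)$ has positive Ricci curvature.
\end{proposition}
{\it Proof.}
Let $m$ be the least integer with $m\ge\delta^{-3/2}$.
By Lemma \ref{lem-ricci},
$$m\alpha+\alpha'\ge(1-C\delta^{1/4}-Cm\delta^2)\,\omega_*+(m-C\delta^{-5/4})\,\gamma\ge\tfrac12\omega_*$$
for small $\delta$.
Fix such a $\delta$, and set $K=K_0+m\nu$ and $L=L_0+\nu$.
Then
$$\Ric(B_{K,L},\omega_\delta)|_{B'}\ge\Ric(B',\omega_\delta)+\frac{\nu}{2}\,\omega_* .$$
Since $B'$ is compact, this is positive for large $\nu$.
By Lemma \ref{lem-slice}, the Ricci curvature is then positive on every nonzero tangent vector of $B_{K,L}$. \hfill $\Box$

\subsection{The involutions}

\noindent
{\it Proof of Theorem \ref{thm-Fano}.}
Let $\sigma$ be the complex conjugation of all coordinates, and let $\tau$ change the signs of all $u_j$ and $\zeta_i$.
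They induce commuting involutions of $B_{K,L}$, which are anti-holomorphic and holomorphic, respectively.
They preserve $\Phi$, so they are isometries.
The involution $\tau$ fixes the submanifold $B_{0,0}$ and acts by $-1$ on its normal bundle.
So $B_{0,0}$ is a union of connected components of the fixed point set of $\tau$.

On $\mathcal{V}_{0,0}$, every $e_j$ is nonzero and $a_1,a_2$ are injective.
Consider the open subset on which $x_0\ne0$ and $p_1,p_2$ are surjective.
There we can normalize $x_0=e_0=\dots=e_r=1$, and the remaining group is $GL(k,\C)^2$.
So $z=(x,a_1p_1,a_2p_2)$ identifies the corresponding open subset of $Z_{0,0}$ with the product of $\C^N$ and the two manifolds of complex matrices of rank $k$.
Its real locus is $W_N$, and $B_{0,0}$ is defined in it by $q_1=\dots=q_r=0$.
By Proposition \ref{prop-quadrics} $(1)$, the common fixed point set of $\sigma$ and $\tau$ in $B_{K,L}$ contains $f(M)$ and has dimension $n$ along it.
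Since $M$ is closed and connected, $f(M)$ is a connected component of this set.

In the same normalization, $N_0=1$ and $N_j=|z|^2$ for $j\ge1$.
So $\gamma=r\,dd^c\log|z|^2$ on this open set.
By (\ref{omega}), the metric induced on $M$ by $\omega_\delta$ is independent of $K$ and $L$, and converges in $C^\infty$ to a constant multiple of $f^*g_{FS}$ as $\delta\to0$.
We choose $\delta$ small, and then $K,L$ as in Proposition \ref{prop-positive}.
Let $B$ be the connected component of $B_{K,L}$ containing $f(M)$.
By Proposition \ref{prop-quadrics} $(2)$, a constant multiple $\omega$ of $\omega_\delta$ has the required properties. \hfill $\Box$

\section{The main theorem and its optimality}

\noindent
{\it Proof of Theorem \ref{main}.}
Apply Theorem \ref{thm-Fano} with $l=\nu$ and $\epsilon=1/\nu$.
Then apply Theorem \ref{thm-CY} to the resulting quadruple, with an error so small that the metric on $M$ changes by less than $1/\nu$ in the $C^\nu$-norm.
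We obtain $M\subset B\subset X_\nu$.
Since $B$ is a component of $X_\nu^\iota$ and $M$ is a component of $B^\sigma\cap B^\tau$, the manifold $M$ is a component of the common fixed point set of $\sigma,\tau,\iota$.
The induced metric differs from $g$ by less than $2/\nu$ in the $C^\nu$-norm. \hfill $\Box$

\medskip
Finally, we show that the analyticity assumption of \cite{Br} does not suffice for an exact embedding in the compact case, in any codimension.

\begin{proposition}\label{sharp}
Let $M$ be a closed real analytic manifold of dimension $n\ge2$.
The real analytic metrics on $M$ which admit no totally geodesic isometric immersion into a closed Einstein manifold are $C^\infty$-dense in the space of all metrics.
\end{proposition}
{\it Proof.}
Let $\mathcal{N}_l$ be the space of $l$-jets at $0$ of metrics on $\R^n$ satisfying $\sum_jg_{ij}(x)x_j=x_i$, that is, of metrics in normal coordinates.
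It is an affine space, and $\dim\mathcal{N}_l\to\infty$ as $l\to\infty$.

There are only countably many closed smooth manifolds.
By Koiso's theorem \cite[Theorem 12.49]{Bes}, the Einstein metrics near a given one lie, up to diffeomorphism, in a finite-dimensional smooth family of metrics.
By second countability, countably many such families contain all closed Einstein manifolds up to isometry.
For one family, consider the finite-dimensional manifold of triples consisting of a member, a point and an orthonormal $n$-frame.
Restricting the metric in normal coordinates to the span of the frame, we get a smooth map from this manifold to $\mathcal{N}_l$.
For large $l$, its image is a countable union of compact sets of measure zero, so it is meagre.
It contains the normal jets of all totally geodesic $n$-dimensional submanifolds of the members.

Fix an analytic metric $g_0$ on $M$, a point $o\in M$ with a basis of $T_oM$, and an analytic embedding $M\subset\R^q$.
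Let $\mathcal{A}$ be the Banach space of real symmetric $2$-tensors whose coefficients extend to bounded holomorphic functions on a ball in $\C^q$ containing $M$.
For small $h\in\mathcal{A}$, take the $l$-jet of $g_0+h|_M$ in the normal coordinates at $o$ given by orthonormalizing the basis.
This defines a continuous open map to $\mathcal{N}_l$.
Indeed, $\mathcal{A}$ surjects onto the $l$-jets of symmetric tensors at $o$, and the passage to normal coordinates has a right inverse through each jet, given by a fixed change of coordinates.
So the set of $h$ for which $g_0+h|_M$ admits an immersion as in the statement is meagre.
By Baire's theorem, there are arbitrarily small $h$ outside it.
Since analytic metrics are dense, the proposition follows. \hfill $\Box$

\end{document}
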